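# Small-time global exact controllability of the Korteweg–de Vries and Benjamin–Ono equations on the circle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the KdV equation, the Benjamin–Ono equation and the fractional equations between them can be steered between any two states of equal mean, in any positive time, by a mass-preserving force supported in any nonempty open subset of the circle. Earlier results required small data or a time depending on the size of the data. The proof combines the localized smoothing feedback of Linares and Rosier with two ways of removing a large state quickly: Runge approximation when the dispersion is nonlocal, and the shift produced by a train of fast solitons for KdV.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, $D=|\partial_x|$ and $1\le\alpha\le2$. We consider real solutions of
$$u_t+Au+uu_x=f,\qquad A=-D^\alpha\partial_x,\qquad x\in\mathbb T. \tag{1}$$
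This is the Korteweg–de Vries (KdV) equation for $\alpha=2$ and the Benjamin–Ono (BO) equation for $\alpha=1$.

Write $[u]$ for the mean of $u$, and fix a nonempty open set $\omega\subset\mathbb T$. A control $f$ is *admissible* if $[f(t)]=0$ and $f(t)$ is supported in a fixed compact subset of $\omega$. Such a control has the form $a(h-\int ah)$ used in [16, 18, 17, 22], for any smooth $a$ that is positive on $\omega$: take $h=f/a$.

### Previous results

* **KdV.** Russell and Zhang [22] proved exact controllability in any time for small data. Laurent, Rosier and Zhang [17] proved it for large data in $H^s$, $s\ge0$, in a time depending on the size of the data.
* **BO.** Linares and Rosier [18] proved exact controllability for small data in $H^s$, $\frac12<s\le2$, with controls in $L^2H^{s-1/2}$. Laurent, Linares and Rosier [16] proved it in $L^2$, in any time for small data and in large time for large data.
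* **The range $1<\alpha<2$.** Stabilization by localized damping is studied in [12, 24]. The global controllability theorem of [24] uses a control acting on the whole circle.
* **Large data in small time.** The known results use forces that are not localized. Chen [7] and Zhao [25] obtain approximate controllability of KdV and BO by trigonometric forces. Chapouly [6] obtains global exact controllability of KdV on an interval with three boundary controls and an additional force acting on the whole interval.

The papers [16, 17] leave open whether the control time can be independent of the size of the data. To our knowledge this question has remained open for both equations. We show that the time can be arbitrary.

### New results

**Theorem 1.** *Let $1\le\alpha\le2$, $s\ge0$ and $s>\frac32-\alpha$. Let $T>0$ and let $u_0,u_1\in H^s(\mathbb T)$ satisfy $[u_0]=[u_1]$. There are an admissible control $f\in L^2(0,T;H^{s-\alpha/2})$ and a solution*
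$$u\in C([0,T];H^s)\cap L^2(0,T;H^{s+\alpha/2})\cap L^1(0,T;W^{1,\infty})$$
*of (1) with $u(0)=u_0$ and $u(T)=u_1$. In this class, $u$ is uniquely determined by $u_0$ and $f$.*

For KdV and BO we also obtain the result in the exact spaces of [17] and [16].

**Theorem 2.** *Let either $\alpha=2$ and $s\ge0$, or $\alpha=1$ and $s=0$. For every $T>0$ and all $u_0,u_1\in H^s(\mathbb T)$ with $[u_0]=[u_1]$, there is an admissible $f\in L^2(0,T;H^s)$ such that the solution $u\in C([0,T];H^s)$ of (1) with $u(0)=u_0$ satisfies $u(T)=u_1$.*

The solution in Theorem 2 is the usual one. For fixed $[u_0]$, the map $(u_0,f)\mapsto u\in C([0,T];L^2)$ extends continuously from smooth data to $u_0\in L^2$ and mean-zero $f\in L^2(0,T;L^2)$. See [3, 17] for KdV and [16, Theorem 1.3] for BO.

The next consequence dispenses with the interior force used in [6].

**Corollary 3.** *Let $L,T>0$, $s\ge0$ and $y_0,y_1\in H^s(0,L)$. There is a solution $y\in C([0,T];H^s(0,L))\cap L^2(0,T;H^{s+1}(0,L))$ of $y_t+y_{xxx}+yy_x=0$ with $y(0)=y_0$ and $y(T)=y_1$. If $s>\frac12$, the boundary controls $y(\cdot,0)$, $y(\cdot,L)$, $y_x(\cdot,L)$ belong to $L^2(0,T)$.*

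The analogous statement for the viscous Burgers equation is false [14]. We do not estimate the cost of our controls.

### Method

The idea of Linares and Rosier [18] is to include in the control a localized dissipative feedback of positive order. Dispersion carries the resulting smoothing around the circle, and this makes the contraction principle available. We use this idea twice. It turns a large rough state into a smooth one in arbitrarily short time (§3). It also gives exact controllability near every smooth trajectory (§4).

It then suffices to find one fast trajectory from near a given smooth state to near zero. For $\alpha<2$, we dualize a unique continuation property that extends the one in [18] (§5). This is Runge approximation in the sense of [10, 13]. For KdV that argument is unavailable. Instead we send many fast solitons through the state, and their accumulated phase shifts move it out of the uncontrolled region (§6). The use of a large auxiliary solution is in the spirit of Coron's return method [8].

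## 2. Notation and reduction

Let $\Lambda=(1-\partial_x^2)^{1/2}$. We write $\|\cdot\|_\sigma$ and $(\cdot,\cdot)_\sigma$ for the norm and inner product of $H^\sigma$, omitting $\sigma=0$, and $H_0^\sigma$ for the mean-zero subspace. Put
$$\gamma=\alpha/2,\qquad Z^\sigma_\tau=C([0,\tau];H^\sigma)\cap L^2(0,\tau;H^{\sigma+\gamma}).$$
We use the classical fact that (1), with smooth data and force, has a local smooth solution which persists while its $H^2$ norm is bounded.

For the existence statements in Theorems 1 and 2, it suffices to prove the following in the relevant class.

**(N)** *For every $\omega$ and $T>0$, every $u_0\in H^s_0$ can be steered to $0$ in time at most $T$.*

Indeed, (1) is invariant under $(u,f)\mapsto(\mu+u(t,x-\mu t),\,f(t,x-\mu t))$. Apply (N) with a small interval $\omega'$ and a time so short that $\omega'+\mu t$ stays in a compact subset of $\omega$. This steers any state of mean $\mu$ to the constant $\mu$ in arbitrarily short time. The symmetry $u\mapsto u(T-t,-x)$, applied with the control region $-\omega$, then steers $\mu$ to $u_1$. In between, we rest at $\mu$.

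For the uniqueness in Theorem 1, let $d=u-\tilde u$ be the difference of two solutions. Then $d_t+Ad=-\frac12((u+\tilde u)d)_x\in L^1L^2$, so
$$\tfrac{d}{dt}\|d\|^2=-\tfrac12\int(u+\tilde u)_x\,d^2\,dx.$$
Gronwall's lemma gives $d=0$.

## 3. The smoothing feedback

Fix a real $\chi\in C_c^\infty(\omega)$, $\chi\not\equiv0$, and set
$$Ev=\Lambda^{\gamma-1}(\chi v_x),\qquad B=E^*E=-\partial_x\,\chi\,\Lambda^{\alpha-2}\chi\,\partial_x .$$
Every element of the range of $E^*$ has mean zero and is supported in $\operatorname{supp}\chi$. The operator $B$ has principal symbol $\chi^2|\xi|^\alpha$. It is our version of the feedback in [18].

**Lemma 4.** *Let $U,V\in C^\infty([0,T]\times\mathbb T)$ be real, and let $P=\partial_t\pm A+B+U\partial_x+V$. For $\sigma\in\mathbb R$, $\tau\le T$, $v_0\in H^\sigma$ and $g\in L^2(0,\tau;H^{\sigma-\gamma})$, the problem $Pv=g$, $v(0)=v_0$ has a unique solution in $Z_\tau^\sigma$. It satisfies*
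$$\|v\|_{Z^\sigma_\tau}\le Ce^{K\tau}\big(\|v_0\|_\sigma+\|g\|_{L^2H^{\sigma-\gamma}}\big), \tag{2}$$
$$\|tv\|_{Z^{\sigma+\alpha}_\tau}\le Ce^{K\tau}\big(\|v\|_{Z_\tau^\sigma}+\|tg\|_{L^2H^{\sigma+\gamma}}\big). \tag{3}$$
*The constants are independent of $\tau$, and $C$ is also independent of $U,V$. If $g=0$, then $v$ is smooth for $t>0$.*

*Proof.* We propagate the smoothing with a weight of Kato type [15]. Choose a smooth periodic $\rho>0$ with
$$\pm\frac{\alpha+1}{2}\,\frac{\rho'}{\rho}=[\chi^2]-\chi^2 .$$
This is possible because the right side has mean zero.

Let $v$ be a sufficiently regular solution. Then $w=\Lambda^\sigma v$ satisfies
$$w_t\pm Aw+\Lambda^\sigma B\Lambda^{-\sigma}w+Uw_x+R(t)w=\Lambda^\sigma g,$$
where $R(t)=[\Lambda^\sigma,U]\partial_x\Lambda^{-\sigma}+\Lambda^\sigma V\Lambda^{-\sigma}$ is uniformly bounded on $L^2$.

Since $A$ is skew-adjoint, the symmetric part of $\rho A$ is $-\frac12[A,\rho]$. Its principal symbol is $\frac{\alpha+1}{2}\rho'|\xi|^\alpha$. By the choice of $\rho$, the symmetric part of $\rho(\pm A+\Lambda^\sigma B\Lambda^{-\sigma})$ is therefore
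$$[\chi^2]\,\Lambda^\gamma\rho\Lambda^\gamma+\text{an operator of order }\alpha-1 .$$
We have $\alpha-1\le\gamma$ and $(\rho Uw_x,w)=-\frac12((\rho U)_xw,w)$. Pairing the equation with $\rho w$ and using Young's inequality gives
$$\frac d{dt}(\rho w,w)+c\|w\|_\gamma^2\le K(\rho w,w)+C\|g\|_{\sigma-\gamma}^2,$$
where $c,C>0$ depend only on $\chi$ and $\alpha$. This proves (2) as an a priori estimate.

The estimate is uniform if we add $\nu\partial_x^4$, $0<\nu\le1$, to $P$, because $(\rho\,\partial_x^4w,w)\ge-C\|w\|^2$. Letting $\nu\to0$ gives existence for smooth data, and density gives it in general. The a priori estimate at level $r-4$ gives uniqueness in $C([0,\tau];H^r)$ for every $r$.

Finally, $P(tv)=v+tg$ and $tv$ vanishes at $t=0$. So (2) at level $\sigma+\alpha$ gives (3). When $g=0$, repeated use of (3) from successive initial times gives smoothness. ∎

**Lemma 5.** *Let $s$ be as in Theorem 1, $\sigma\ge s$ and $j\in\{0,1\}$. Uniformly in $\tau$,*
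$$\|t^j(vw)_x\|_{L^2H^{\sigma-\gamma}}\le C\big(\|v\|_{Z^s_\tau}\|t^jw\|_{Z_\tau^\sigma}+\|w\|_{Z^s_\tau}\|t^jv\|_{Z_\tau^\sigma}\big).$$

*Proof.* Put $r=\sigma+1-\gamma\ge0$ and $\theta=(1-\gamma)/\gamma\in[0,1]$. Interpolation gives
$$Z^\sigma_\tau\subset L^{2/\theta}H^{r},\qquad Z^s_\tau\subset L^{2/(1-\theta)}H^{s+\alpha-1}\subset L^{2/(1-\theta)}L^\infty,$$
where the last inclusion uses $s+\alpha-1>\frac12$. Now apply $\|vw\|_r\le C(\|v\|_{L^\infty}\|w\|_r+\|w\|_{L^\infty}\|v\|_r)$ and Hölder's inequality in time. ∎

**Proposition 6.** *Let $s$ be as in Theorem 1 and $T>0$. The feedback $f=-Bu$ steers any $u_0\in H_0^s$ to a $C^\infty$ state at some time $t_*\le T$, with $(u,f)$ in the class of Theorem 1.*

*Proof.* Let $U(x)$ be a smooth approximation of $u_0$, and write $u=U+v$. The closed-loop equation becomes
$$v_t+Av+Bv+(Uv)_x=-F-vv_x,\qquad F=AU+BU+UU_x .$$
Given $v$ on the right side, let $\Gamma v$ be the solution of the resulting linear equation with initial value $u_0-U$. Put $\|v\|_Y=\|v\|_{Z^s_\tau}+\|tv\|_{Z_\tau^{s+\alpha}}$. If $\tau\le1$ is so small that $e^{K\tau}\le2$, Lemmas 4 and 5 give
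$$\|\Gamma v\|_Y\le C_0\big(\|u_0-U\|_s+\tau^{1/2}\|F\|_{s+1}+\|v\|_Y^2\big),$$
$$\|\Gamma v-\Gamma w\|_Y\le C_0(\|v\|_Y+\|w\|_Y)\|v-w\|_Y,$$
with $C_0$ independent of $U$. Choose first $U$ close to $u_0$ in $H^s$, and then $\tau\le T$ small. Then $\Gamma$ is a contraction of a small ball of $Y$.

This gives a solution $u\in Z^s_\tau\cap C((0,\tau];H^{s+\alpha})$, with $Bu\in L^2H^{s-\gamma}$. Choose $\theta\in[0,1)$ with $s+\theta\alpha>\frac32$. Interpolation gives $\|v(t)\|_{s+\theta\alpha}\le Ct^{-\theta}$, so $u\in L^1W^{1,\infty}$.

The difference estimate also holds with $Z^s_\tau$ in place of $Y$. For any closed-loop solution in $Z^s$, the norm $\|u-U\|_{Z^s_{\tau'}}$ is small when $U$ is close to the initial state and $\tau'$ is small. Hence closed-loop solutions are unique in $Z^s$.

All of this applies at every level $s'\ge s$. So if $u(t_0)\in H^{s'}$ with $t_0<\tau$, then $u\in C((t_0,t_1];H^{s'+\alpha})$ for some $t_1>t_0$. By induction there are nested compact intervals $I_j\subset(0,\tau)$ of positive length with $u\in C(I_j;H^{s+j\alpha})$. Take $t_*\in\bigcap_jI_j$. ∎

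## 4. Exact controllability near smooth trajectories

The next lemma is the periodic form of the antilocality of $D^\alpha$, which goes back to M. Riesz [21]. The case $\alpha=1$ is used in [18]. We include a proof.

**Lemma 7.** *Let $0<\alpha<2$. If $y\in\mathcal D'(\mathbb T)$ and $y=D^\alpha y=0$ on a nonempty open interval, then $y=0$.*

*Proof.* By mollifying and translating, we may assume that $y$ is smooth and the interval is $(-\delta,\delta)$. Regard $y$ as a periodic function on $\mathbb R$, and define
$$F_\pm(z)=\int_\delta^\infty y(\pm t)\,(t\mp z)^{-1-\alpha}\,dt .$$
The function $F_+$ is holomorphic off $[\delta,\infty)$, and $F_-$ is holomorphic off $(-\infty,-\delta]$. The formula
$$D^\alpha y(x)=c_\alpha\,\mathrm{p.v.}\!\int_{\mathbb R}\frac{y(x)-y(t)}{|x-t|^{1+\alpha}}\,dt,\qquad c_\alpha>0,$$
shows that $F_+=-F_-$ on $(-\delta,\delta)$. So $F_+$ and $-F_-$ together define an entire function. For $\pm\operatorname{Re}z\le0$,
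$$|F_\pm(z)|\le\|y\|_{L^\infty}\int_\delta^\infty(t+|\operatorname{Re}z|)^{-1-\alpha}dt .$$
By Liouville's theorem the entire function is zero. Differentiating $F_+$ at $0$ shows that the finite measure $y(t)t^{-1-\alpha}dt$ on $[\delta,\infty)$ annihilates every polynomial in $1/t$. By the Weierstrass theorem, $y=0$ on $[\delta,\infty)$, and by periodicity $y=0$. ∎

For $\alpha=2$ we use instead the theorem of Saut and Scheurer [23]. It implies that a smooth solution of $y_t+y_{xxx}+r_1y_x+r_0y=0$ on $(0,T)\times\mathbb T$, with smooth coefficients, is zero if it vanishes on $(0,T)\times I$ for a nonempty open interval $I$.

**Proposition 8.** *Let $m\ge2$, and let $U$ be a smooth mean-zero solution of (1) on $[0,T]$ with $f=0$. There is $\varepsilon>0$ such that, whenever $a,b\in H_0^m$ satisfy $\|a-U(0)\|_m<\varepsilon$ and $\|b-U(T)\|_m<\varepsilon$, some admissible $f\in L^2H^{m-\gamma}$ steers $a$ to $b$ along a solution in $Z^m_T$.*

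*Proof.* Let $Pv=v_t+Av+Bv+(Uv)_x$. Define $\mathcal L:L^2(0,T;H^m)\to H_0^m$ by $\mathcal Lh=v(T)$, where $Pv=E^*h$ and $v(0)=0$. It is bounded by Lemma 4. We show that it is onto.

For $z_T\in H_0^{-m}$ we have $\mathcal L^*z_T=Ez$, where
$$-z_t-Az+Bz-Uz_x=0,\qquad z(T)=z_T .$$
After reversing time, Lemma 4 applies to this equation. Thus $\|z\|_{L^2H^{\gamma-m}}\le C\|z_T\|_{-m}$, the solution is smooth for $t<T$, and the map $z_T\mapsto z(0)\in H^{-m}$ is compact by (3). Moreover,
$$\tfrac12\tfrac d{dt}\|z\|_{-m}^2=(E^*Ez-Uz_x,z)_{-m}\le C\|Ez\|_{-m}\|z\|_{\gamma-m}+C\|z\|_{-m}^2 .$$
Gronwall's lemma and Young's inequality give
$$\|z_T\|_{-m}\le C\|\mathcal L^*z_T\|_{L^2H^{-m}}+C\|z(0)\|_{-m}. \tag{4}$$

Suppose $\mathcal L^*z_T=0$. Then $\chi z_x=0$ and $Bz=0$. So $y=z_x$ solves $y_t+Ay+(Uy)_x=0$ and vanishes on $(0,T)\times I$, where $I$ is an interval on which $\chi\ne0$. If $\alpha=2$, the Saut–Scheurer theorem gives $y=0$. If $\alpha<2$, the equation gives $y_x=D^\alpha y_x=0$ on $I$. Lemma 7 then gives $y_x=0$ everywhere, and again $y=0$. Hence $z_T$ is constant, and so it is zero.

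Thus $\mathcal L^*$ is injective, and the compact term in (4) can be dropped. Otherwise there would be unit vectors $z_T^n$ with $\mathcal L^*z_T^n\to0$. By (4) and compactness, a subsequence would converge to a unit vector in $\ker\mathcal L^*$. Therefore $\mathcal L$ is onto and has a bounded right inverse $\mathcal J$.

Given $v\in Z^m_T$, let $\tilde v$ solve $P\tilde v=-vv_x$ with $\tilde v(0)=a-U(0)$. It has mean zero. Put $h=\mathcal J(b-U(T)-\tilde v(T))$, and define $\Gamma v$ by
$$P\,\Gamma v=E^*h-vv_x,\qquad \Gamma v(0)=a-U(0).$$
Then $\Gamma v(T)=b-U(T)$. In the norm of $Z^m_T$, Lemmas 4 and 5 give $\|\Gamma v\|\le C(\varepsilon+\|v\|^2)$ and $\|\Gamma v-\Gamma w\|\le C(\|v\|+\|w\|)\|v-w\|$. For small $\varepsilon$ there is a fixed point $v$. Take $u=U+v$ and $f=-Bv+E^*h$. ∎

The next two sections prove the global step.

**Proposition 9.** *Let $a\in C^\infty(\mathbb T)$ have mean zero, let $m\ge2$ be an integer, and let $T,\varepsilon>0$. For some $T'\le T$ there is a smooth mean-zero solution $\bar u$ of (1) on $[0,T']$, with a smooth admissible control, such that $\|\bar u(0)-a\|_m<\varepsilon$ and $\|\bar u(T')\|_m<\varepsilon$.*

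## 5. Proof of Proposition 9 for $1\le\alpha<2$

A large bump $\phi$ placed inside $\omega$ acts outside $\omega$ as the force $-A\phi$, while its contribution to the nonlinear term stays inside $\omega$. Together with forces supported in $\omega$, these forces are dense.

**Lemma 10.** *For every $\sigma\ge0$, the space*
$$\mathcal R=\{\psi-A\phi:\ \phi,\psi\in C_c^\infty(\omega),\ [\phi]=[\psi]=0\}$$
*is dense in $H_0^\sigma$.*

*Proof.* If $z\in H_0^{-\sigma}$ annihilates $\mathcal R$, then $z_x=(Az)_x=0$ in $\omega$. Hence $z_{xx}=D^\alpha z_{xx}=0$ in $\omega$. Lemma 7 gives $z_{xx}=0$, so $z=0$. ∎

Let $g=\psi-A\phi\in\mathcal R$. We apply $g$ as a large force for a short time, as in the Agrachev–Sarychev method [1]. Fix $\vartheta\in C_c^\infty(0,1)$ with $\vartheta\ge0$ and $\int\vartheta=1$, and put $\vartheta_\delta(t)=\delta^{-1}\vartheta(t/\delta)$. Let $w$ solve
$$w_t+Aw+ww_x=\vartheta_\delta\,g,\qquad w(0)=a .$$
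The function $w^0=a+g\int_0^t\vartheta_\delta$ is bounded in every $H^\sigma$, uniformly in $t$ and $\delta$. The difference $y=w-w^0$ satisfies
$$y_t+Ay+yy_x+(w^0y)_x=-Aw^0-w^0w^0_x,\qquad y(0)=0 .$$
The usual energy estimate gives $\frac d{dt}\|y\|_m\le C(1+\|y\|_m^2)$, with $C$ independent of $\delta$. So for small $\delta$, the solution $w$ is smooth on $[0,\delta]$ and $\|w-w^0\|_m\le C\delta$ there.

Set $\bar u=w+\vartheta_\delta\phi$. The two terms containing $A\phi$ cancel, and
$$\bar u_t+A\bar u+\bar u\bar u_x=\vartheta_\delta\psi+\vartheta_\delta'\phi+\big(\vartheta_\delta\phi w+\tfrac12\vartheta_\delta^2\phi^2\big)_x .$$
The right side is smooth and admissible. As $\delta\to0$,
$$\bar u(0)=a,\qquad \|\bar u(\delta)-a-g\|_m=O(\delta),\qquad\int_0^\delta\|\bar u_x\|_{L^\infty}dt\le\|\phi'\|_{L^\infty}+O(\delta). \tag{5}$$
Choose $g$ with $\|a+g\|_m<\varepsilon$ by Lemma 10, and then take $\delta$ small. ∎

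## 6. Proof of Proposition 9 for KdV

The substitution $u=-6q$ turns the unforced equation into
$$q_t+q_{xxx}-6qq_x=0. \tag{6}$$
Until §6.4 we work on the real line. For $q(0)\in C_c^\infty(\mathbb R)$, equation (6) has a solution $q\in C^\infty([0,T];H^\infty(\mathbb R))$ [2].

**Proposition 11.** *Let $q$ be such a solution, let $M\ge1$ be an integer, and put $\ell=\log(1+M)$. There are smooth solutions $q^n$ of (6) on $[0,T]\times\mathbb R$ such that*
$$q^n(0,\cdot)\to q(0,\cdot),\qquad q^n(T,\cdot)\to q(T,\cdot+2\ell)\qquad\text{in }C^\infty_{\rm loc}(\mathbb R).$$

We obtain $q^n$ by adding $Mn$ solitons with speeds of order $n^2$. They are far to the left at time $0$ and far to the right at time $T$.

We use the classical Darboux–Crum theorem [9, 19] in the following form. Consider the Lax system
$$\psi_{xx}=(q+k^2)\psi,\qquad\psi_t=(2q-4k^2)\psi_x-q_x\psi. \tag{7}$$
If $q$ solves (6), if $\phi_1,\dots,\phi_N$ are smooth solutions of (7) for distinct values of $k^2$, and if their Wronskian $W$ in $x$ is positive, then $q-2(\log W)_{xx}$ solves (6).

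### 6.1. One Darboux transformation is almost a translation

**Lemma 12.** *Let $m\ge2$ and $R>0$. There are $k_0,C$ such that, for $p\in H^\infty(\mathbb R)$ with $\|p\|_m\le R$ and real $k$ with $|k|\ge k_0$, the equation*
$$r'+2kr+r^2=p \tag{8}$$
*has a unique solution $r=r(k,p)\in H^1(\mathbb R)$. It belongs to $H^\infty$ and satisfies $|k|\,\|r\|_m+\|r\|_{m+1}\le C$. The function $\mathcal D_kp=p-2r'$ satisfies*
$$\|\mathcal D_kp\|_m^2\le\|p\|_m^2+Ck^{-2},\qquad\|\mathcal D_kp-p(\cdot-1/k)\|_{m-2}\le Ck^{-2}. \tag{9}$$

*Proof.* The operator $(2k+\partial_x)^{-1}$ has norm at most $1/(2|k|)$ on $H^m$. So for large $|k|$, the map $r\mapsto(2k+\partial_x)^{-1}(p-r^2)$ is a contraction of the ball $\|r\|_m\le R/|k|$. Equation (8) gives the $H^{m+1}$ bound and the higher regularity.

The difference $d$ of two $H^1$ solutions satisfies $d'=-(2k+r_1+r_2)d$. Since $r_1,r_2$ vanish at infinity, a nonzero $d$ would grow exponentially at one end of the line. This proves uniqueness.

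Next,
$$\|\mathcal D_kp\|_m^2-\|p\|_m^2=-4(r',2kr+r^2)_m=-4(r',r^2)_m=O(k^{-2}).$$
Differentiating (8) gives $\mathcal D_kp=p-p'/k+(r''+(r^2)')/k$. The last term is $O(k^{-2})$ in $H^{m-2}$, and Taylor's formula gives the second bound in (9). ∎

### 6.2. Solutions of the Lax system

For large $|k|$ let $w=k+r(k,q(t))$, so that $q=w_x+w^2-k^2$. The contraction argument and (8) show that $w-k\in C^\infty([0,T];H^\infty)$. Miura's identity [20] reads
$$q_t+q_{xxx}-6qq_x=(\partial_x+2w)\big(w_t+w_{xxx}-6(w^2-k^2)w_x\big).$$
The operator $\partial_x+2w$ is injective on $H^1$, by the argument used for uniqueness above. Therefore
$$w_t=(2w^3-6k^2w-w_{xx})_x=\big((2q-4k^2)w-q_x\big)_x .$$
So the form $w\,dx+((2q-4k^2)w-q_x)\,dt$ is closed. Let $\log\psi_k$ be its primitive vanishing at $(t,x)=(T/2,0)$. Then $\psi_k>0$ solves (7). Since $w=k+O(1/|k|)$,
$$\log\psi_k=-4k^3(t-T/2)+O(|k|) \tag{10}$$
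uniformly on compact subsets of $[0,T]\times\mathbb R$.

### 6.3. Proof of Proposition 11

Let $N=Mn$ and $\kappa_j=n+j$ for $1\le j\le N$. Then
$$\sum_j\kappa_j^{-2}\le\frac1n,\qquad\sum_j\kappa_j^{-1}\to\ell\quad(n\to\infty).$$
Below, $n$ is large. Constants may depend on $q$, $M$, $T$, the number of derivatives and the compact set considered, but not on $n$.

**Step 1: iterated transformations.** Fix signs $e=(e_1,\dots,e_N)\in\{\pm1\}^N$. Put $k_j=e_j\kappa_j$, $q_0=q$ and $q_j=\mathcal D_{k_j}q_{j-1}$.

Fix $m$, and apply Lemma 12 with $R=1+\sup_t\|q(t)\|_m$. By induction, the first bound in (9) shows that all $q_j$ are defined and satisfy $\|q_j\|_m^2\le\|q\|_m^2+C/n\le R^2$. Write $q^e=q_N$. Summing the second bound in (9), and using the translation invariance of the norm, we get
$$\Big\|q^e(t)-q\Big(t,\cdot-\sum_jk_j^{-1}\Big)\Big\|_{m-2}\le C/n. \tag{11}$$
For $i\le j$, the functions $r_{j,i}=r(k_j,q_{i-1})$ satisfy $\|r_{j,i}\|_m\le C/n$. All these bounds are uniform in $e$ and $t$.

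For $i<j$ put $d_{j,i}=k_j-k_i+r_{j,i}-r_{i,i}$. Since $\kappa_j-\kappa_i\ge1$,
$$\tfrac12\le e_j\,d_{j,i}\le Cn. \tag{12}$$

**Step 2: the Wronskian for fixed signs.** Put $w_i=k_i+r_{i,i}$. Define $\psi_{j,1}=\psi_{k_j}$, and $\psi_{j,i+1}=(\partial_x-w_i)\psi_{j,i}$ for $i<j$. We claim that $\psi_{j,i}$ has no zeros and that
$$\partial_x\psi_{j,i}/\psi_{j,i}=k_j+r_{j,i}. \tag{13}$$
This holds for $i=1$. Assume it holds for some $i<j$. Then $\psi_{j,i+1}=d_{j,i}\psi_{j,i}$, which has no zeros by (12). The factorizations
$$(\partial_x+w_i)(\partial_x-w_i)=\partial_x^2-q_{i-1}-k_i^2,\qquad(\partial_x-w_i)(\partial_x+w_i)=\partial_x^2-q_i-k_i^2$$
show that $\partial_x^2\psi_{j,i+1}=(q_i+k_j^2)\psi_{j,i+1}$. The logarithmic derivative of $\psi_{j,i+1}$ is $k_j+r$, where $r=r_{j,i}+\partial_xd_{j,i}/d_{j,i}\in H^1$. So $r$ solves (8) with $k=k_j$ and $p=q_i$. By uniqueness $r=r_{j,i+1}$, which proves the claim.

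We now apply repeatedly the identity
$$\operatorname{Wr}(\varphi_1,\dots,\varphi_N)=\varphi_1\operatorname{Wr}(\mathcal T\varphi_2,\dots,\mathcal T\varphi_N),\qquad \mathcal T=\partial_x-\varphi_1'/\varphi_1 .$$
It gives $\operatorname{Wr}(\psi_{k_1},\dots,\psi_{k_N})=\prod_j\psi_{j,j}$. Hence
$$W_e:=\Big(\prod_je_j^{\,j-1}\Big)\operatorname{Wr}(\psi_{k_1},\dots,\psi_{k_N})=\prod_j\psi_{k_j}\prod_{i<j}e_jd_{j,i}>0 .$$
By (13), $\partial_x\log W_e=\sum_j(k_j+r_{j,j})$. Consequently
$$q-2(\log W_e)_{xx}=q^e,\qquad|\partial_x^l\log W_e|\le C_l\,n^2\quad(l\ge1). \tag{14}$$
By (10) and (12), uniformly in $e$ and on compact sets,
$$\log W_e=-4(t-T/2)\sum_je_j\kappa_j^3+O(n^2\log n). \tag{15}$$

**Step 3: adding the solitons.** The function $\phi_j=\psi_{\kappa_j}+(-1)^{j-1}\psi_{-\kappa_j}$ solves (7) with $k^2=\kappa_j^2$. By multilinearity,
$$W:=\operatorname{Wr}(\phi_1,\dots,\phi_N)=\sum_eW_e>0 .$$
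By the Darboux–Crum theorem, $\tilde q^n=q-2(\log W)_{xx}$ is a smooth solution of (6).

Write $+$ and $-$ for the two constant sign sequences. At $t=0$, formula (15) gives
$$W_e/W_+\le\exp(-4Tn^3+Cn^2\log n)\qquad\text{for all }e\ne+ .$$
Together with (14), this gives at $t=0$, on compact sets and for every $l\ge0$,
$$|\partial_x^l(W/W_+-1)|\le C_l\,2^{Mn}n^{2l}\exp(-4Tn^3+Cn^2\log n)\longrightarrow0 .$$
Since $\tilde q^n=q^+-2(\log(W/W_+))_{xx}$, estimate (11) gives $\tilde q^n(0)\to q(0,\cdot-\ell)$ in $C^\infty_{\rm loc}$.

At $t=T$ the term $W_-$ dominates in the same way, so $\tilde q^n(T)\to q(T,\cdot+\ell)$. Take $q^n(t,x)=\tilde q^n(t,x+\ell)$. ∎

### 6.4. Return to the circle

We may assume $0\in\omega$, and we identify $\mathbb T$ with $[0,2\pi]$. Choose $q(0)\in C_c^\infty(\mathbb R)$ equal to $-a/6$ on $[0,2\pi]$. Since $q(T)\in H^m(\mathbb R)$, the norm of $q(T,\cdot+2\ell)$ in $H^m(0,2\pi)$ tends to $0$ as $M\to\infty$.

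Given $\varepsilon'>0$, take first $M$ and then $n$ large. Then $Q=-6q^n$ solves $Q_t+Q_{xxx}+QQ_x=0$, and
$$\|Q(0)-a\|_{H^m(0,2\pi)}+\|Q(T)\|_{H^m(0,2\pi)}<\varepsilon' .$$
Choose $\zeta\in C_c^\infty(0,2\pi)$ equal to $1$ near $\mathbb T\setminus\omega$, and $\eta\in C_c^\infty(\omega)$ with $[\eta]=1$. Put
$$\tilde u=\zeta Q+(1-\zeta)(1-t/T)\,a,\qquad\bar u=\tilde u-[\tilde u]\,\eta .$$
Then $\bar u$ is smooth and periodic, has mean zero, and equals $Q$ near $\mathbb T\setminus\omega$. So $f=\bar u_t+\bar u_{xxx}+\bar u\bar u_x$ is admissible. Also $\tilde u(0)-a=\zeta(Q(0)-a)$ and $\tilde u(T)=\zeta Q(T)$. Hence $\|\bar u(0)-a\|_m+\|\bar u(T)\|_m\le C\varepsilon'$, which proves Proposition 9. ∎

## 7. Proofs of Theorem 1 and Corollary 3

We prove (N). Fix an integer $m\ge s+2$.

By Proposition 6, we steer $u_0$ to a smooth state $a_0$ in time at most $T/4$. Let $U$ be the smooth unforced solution with $U(0)=a_0$, on an interval $[0,T_1]$ with $T_1\le T/4$. Choose $\varepsilon$ so that Proposition 8 holds on $[0,T_1]$ both for $U$ and for the zero solution. Let $\bar u$ be given by Proposition 9 with $a=U(T_1)$, this $\varepsilon$, and $T'\le T/4$. Then we proceed as follows.

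1. Steer $a_0$ to $\bar u(0)$, by Proposition 8 near $U$.
2. Follow $\bar u$.
3. Steer $\bar u(T')$ to $0$, by Proposition 8 near the zero solution.

The total time is at most $T$. On these last three pieces,
$$u\in C_tH^m,\qquad f\in L^2_tH^{m-1}. \tag{16}$$
So the concatenated trajectory lies in the required class. This proves Theorem 1. ∎

For Corollary 3, the scaling $y\mapsto\lambda^2y(\lambda^3t,\lambda x)$ allows us to assume $L<2\pi$. Extend $y_0,y_1$ to elements of $H^s_0(\mathbb T)$. Apply Theorem 1 with $\alpha=2$ and $\omega=(L,2\pi)$, and restrict the solution to $(0,L)$. The last assertion follows from the trace theorem. ∎

## 8. Proof of Theorem 2

### KdV

By (16), it suffices to replace Proposition 6. We steer $u_0\in H^s_0$ to a trigonometric polynomial in an arbitrarily short time $\tau$, with a control in $L^2H^s$.

Let $S(t)=e^{-t\partial_x^3}$. With $\lambda$ the time frequency, define the Bourgain norms
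$$\|v\|_{\mathcal X}=\|\langle k\rangle^s\langle\lambda-k^3\rangle^{1/2}\hat v\|_{\ell^2_kL^2_\lambda}+\|\langle k\rangle^s\hat v\|_{\ell^2_kL^1_\lambda},$$
$$\|g\|_{\mathcal N}=\|\langle k\rangle^s\langle\lambda-k^3\rangle^{-1/2}\hat g\|_{\ell^2_kL^2_\lambda}+\|\langle k\rangle^s\langle\lambda-k^3\rangle^{-1}\hat g\|_{\ell^2_kL^1_\lambda}.$$
We use the corresponding spaces of mean-zero functions restricted to $[0,\tau]$. The following estimates are standard [3, 17, 11]; see also [5, §2.1]. There is $\theta\in(0,1)$ such that, for $0<\beta<\frac12$ and uniformly in $\tau\le1$,
$$\|v\|_{C_tH^s}\le C\|v\|_{\mathcal X},\qquad\Big\|S(t)v_0+\int_0^tS(t-t')g\,dt'\Big\|_{\mathcal X}\le C(\|v_0\|_s+\|g\|_{\mathcal N}),$$
$$\|(vw)_x\|_{\mathcal N}\le C\tau^\theta\|v\|_{\mathcal X}\|w\|_{\mathcal X},\qquad\|g\|_{\mathcal N}\le C_\beta\,\tau^{1/2-\beta}\|g\|_{L^2H^s}.$$
The last one combines the embedding $X^{s,-1/2+\beta}\subset\mathcal N$ with the usual gain from time localization. We take $\beta=\theta/3$.

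Let $\eta\in C_c^\infty(\omega)$ have $[\eta]=1$, and put $Gh=\eta h-[\eta h]\eta$. Let $\Pi$ be the projection onto the frequencies $|k|>N$. On $\Pi H^s$ consider
$$\mathcal M=\frac1\tau\int_0^\tau\Pi S(-t)GS(t)\,dt .$$
Expand the multiplier $\eta$ in a Fourier series. Its zero mode contributes the identity. For $l\ne0$ we have $|(k+l)^3-k^3|\ge\frac34k^2$, so mode $l$ contributes an operator of norm at most $C\langle l\rangle^s|\hat\eta_l|/(\tau N^2)$. The rank-one term has norm at most $C\|\Pi\eta\|_s$. Hence $\|\mathcal M-I\|\le\frac12$ for large $N=N(\tau)$.

For $y\in H^s$ define the admissible control $\mathcal Fy=-\tau^{-1}GS(t)\mathcal M^{-1}\Pi y$. With $C$ independent of $\tau$,
$$\Pi\int_0^\tau S(-t)\mathcal Fy\,dt=-\Pi y,\qquad\|\mathcal Fy\|_{L^2H^s}\le C\tau^{-1/2}\|y\|_s. \tag{17}$$
For $v\in\mathcal X$ put
$$y_v=u_0-\int_0^\tau S(-t)(vv_x)\,dt,\qquad\Gamma v=S(t)u_0+\int_0^tS(t-t')(\mathcal Fy_v-vv_x)\,dt' .$$
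The estimates above give
$$\|\Gamma v\|_{\mathcal X}\le C\tau^{-\beta}\big(\|u_0\|_s+\tau^\theta\|v\|_{\mathcal X}^2\big),$$
$$\|\Gamma v-\Gamma w\|_{\mathcal X}\le C\tau^{\theta-\beta}(\|v\|_{\mathcal X}+\|w\|_{\mathcal X})\|v-w\|_{\mathcal X}.$$
Since $\theta>2\beta$, for small $\tau$ the map $\Gamma$ is a contraction of the ball of radius $2C\tau^{-\beta}\|u_0\|_s$. Its fixed point $v$ solves (1) with $f=\mathcal Fy_v\in L^2H^s$. By (17), $\Pi v(\tau)=0$. The rest of the proof is as in §7. ∎

### Benjamin–Ono

We use [16, Theorem 1.1(i)], whose sign convention differs from ours by $x\mapsto-x$. Applied with a cutoff compactly supported in $\omega$, it gives $\varepsilon>0$ such that every mean-zero state of $L^2$ norm less than $\varepsilon$ can be steered to $0$ in time $T/2$ by an admissible control in $L^2L^2$. It remains to reach this ball from an arbitrary $u_0\in H^0_0$. We make three choices, in this order.

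1. By Lemma 10, choose $g=\psi-A\phi\in\mathcal R$ with $\|u_0+g\|<\varepsilon/3$.
2. Choose a smooth mean-zero $a$ with $\|a-u_0\|\exp(1+\|\phi'\|_{L^\infty})<\varepsilon/3$.
3. Construct $\bar u$ from $a$ and $g$ as in §5. By (5), for small $\delta\le T/2$ we have $\|\bar u(\delta)\|<2\varepsilon/3$ and $\int_0^\delta\|\bar u_x\|_{L^\infty}dt\le1+\|\phi'\|_{L^\infty}$.

Let $u$ be the solution with initial value $u_0$ and the same smooth control as $\bar u$. For smooth initial values, $d=u-\bar u$ satisfies $\frac d{dt}\|d\|^2=-\int\bar u_xd^2\,dx$. Hence
$$\|u(\delta)-\bar u(\delta)\|\le\|u_0-a\|\exp\Big(\tfrac12\int_0^\delta\|\bar u_x\|_{L^\infty}dt\Big).$$
This inequality extends to $u_0\in H^0_0$ by the continuity of the solution map. Its right side is less than $\varepsilon/3$, so $\|u(\delta)\|<\varepsilon$. This proves (N) and completes the proof of Theorem 2. ∎

## References

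1. A. Agrachev, A. Sarychev, Navier–Stokes equations: controllability by means of low modes forcing, *J. Math. Fluid Mech.* 7 (2005).
2. J. Bona, R. Smith, The initial-value problem for the Korteweg–de Vries equation, *Philos. Trans. Roy. Soc. London A* 278 (1975).
3. J. Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations II, *Geom. Funct. Anal.* 3 (1993). See also [4].
4. J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, Sharp global well-posedness for KdV and modified KdV on $\mathbb R$ and $\mathbb T$, *J. Amer. Math. Soc.* 16 (2003).
5. Y. Chen, S. Xiang, Z. Zhang, J.-C. Zhao, Exponential mixing for Korteweg–de Vries equation with localized noise, arXiv:2608.01863.
6. M. Chapouly, Global controllability of a nonlinear Korteweg–de Vries equation, *Commun. Contemp. Math.* 11 (2009).
7. M. Chen, Global approximate controllability of the Korteweg–de Vries equation by a finite-dimensional force, *Appl. Math. Optim.* 87 (2023).
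8. J.-M. Coron, *Control and Nonlinearity*, AMS, 2007.
9. M. Crum, Associated Sturm–Liouville systems, *Quart. J. Math.* 6 (1955).
10. S. Dipierro, O. Savin, E. Valdinoci, All functions are locally $s$-harmonic up to a small error, *J. Eur. Math. Soc.* 19 (2017).
11. M. B. Erdoğan, N. Tzirakis, *Dispersive Partial Differential Equations*, Cambridge Univ. Press, 2016.
12. C. Flores, S. Oh, D. Smith, Stabilization of dispersion-generalized Benjamin–Ono, *Contemp. Math.* 725 (2019).
13. T. Ghosh, M. Salo, G. Uhlmann, The Calderón problem for the fractional Schrödinger equation, *Anal. PDE* 13 (2020).
14. S. Guerrero, O. Imanuvilov, Remarks on global controllability for the Burgers equation with two control forces, *Ann. Inst. H. Poincaré C* 24 (2007).
15. T. Kato, On the Cauchy problem for the (generalized) Korteweg–de Vries equation, *Adv. Math. Suppl. Stud.* 8 (1983).
16. C. Laurent, F. Linares, L. Rosier, Control and stabilization of the Benjamin–Ono equation in $L^2(\mathbb T)$, *Arch. Ration. Mech. Anal.* 218 (2015); arXiv:1402.2621.
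17. C. Laurent, L. Rosier, B.-Y. Zhang, Control and stabilization of the Korteweg–de Vries equation on a periodic domain, *Comm. Partial Differential Equations* 35 (2010); arXiv:0905.3478.
18. F. Linares, L. Rosier, Control and stabilization of the Benjamin–Ono equation on a periodic domain, *Trans. Amer. Math. Soc.* 367 (2015); arXiv:1209.5014.
19. V. Matveev, M. Salle, *Darboux Transformations and Solitons*, Springer, 1991.
20. R. Miura, Korteweg–de Vries equation and generalizations I, *J. Math. Phys.* 9 (1968).
21. M. Riesz, Intégrales de Riemann–Liouville et potentiels, *Acta Sci. Math. (Szeged)* 9 (1938).
22. D. Russell, B.-Y. Zhang, Exact controllability and stabilizability of the Korteweg–de Vries equation, *Trans. Amer. Math. Soc.* 348 (1996).
23. J.-C. Saut, B. Scheurer, Unique continuation for some evolution equations, *J. Differential Equations* 66 (1987).
24. F. J. Vielma Leal, A. Pastor, Control and stabilization for the dispersion generalized Benjamin equation on the circle, arXiv:2110.10020.
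25. J.-C. Zhao, The Benjamin–Ono equation with 2D control input: approximate controllability and its application, arXiv:2604.24130.
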